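\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\N}{\nabla}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\CC}{\mathcal C}
\newcommand{\IP}[1]{\langle #1\rangle}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\SU}{SU}

\begin{document}

\title[Positive Ricci curvature and steady solitons]{Manifolds of positive Ricci curvature are factors of steady generalized Ricci solitons}
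\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every closed manifold $N$ of positive Ricci curvature there is a compact simply connected Lie group $G$ such that $N\times G$ carries a steady soliton for generalized Ricci flow. More precisely, every weighted metric with positive Bakry-\'Emery Ricci curvature is a smooth limit of bases of Riemannian submersions from compact steady solitons. First we reduce the soliton equations exactly to an Einstein-scalar system on $N$ whose potential is determined by an arbitrary finite graph. Then, starting from Nash's embedding theorem, we find a graph for which this system has a solution near the given metric.
\end{abstract}

\maketitle

\section{Introduction}

The generalized Ricci flow evolves a Riemannian metric $g$ and a closed three-form $H$ by
\begin{equation}
\frac{\partial g}{\partial t}=-2\Rc+\tfrac12H^2,\qquad \frac{\partial H}{\partial t}=-dd^*H,
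\end{equation}
where $H^2_{ij}=H_{ipq}H_j^{pq}$. It is the one-loop renormalization group flow of the sigma model, and after a change of gauge it contains pluriclosed flow (see \cite{GFS}). By \cite{OSW} it is the gradient flow of a Perelman-type functional. The critical points of this functional are the \emph{steady solitons}, the triples $(g,H,f)$ satisfying
\begin{equation}\label{f:soliton}
\Rc-\tfrac14H^2+\N^2f=0,\qquad d^*H+i_{\N f}H=0.
\end{equation}
A basic problem is to decide which compact manifolds, and which geometries, these equations allow.

A compact solution with $H=0$ is Ricci flat. The classical solutions with $H\neq0$ are the bi-invariant metrics on compact Lie groups. Streets \cite{S19} showed that $f$ need not be constant, by constructing solitons on Hopf surfaces and on $S^3$ (see also \cite{SU}). In low dimensions the equations have proved to be very rigid. Zhang and Zhou \cite{ZZ} showed that his examples are the only non-K\"ahler steady pluriclosed solitons on compact complex surfaces. Streets \cite{S26} showed that in dimensions $3$ and $4$ a compact soliton with $H\ne0$ lives on a quotient of $S^3$ or $S^3\times S^1$. In higher dimensions further examples have come from homogeneous spaces \cite{PR1,LW} and from non-K\"ahler Calabi-Yau geometry \cite{ALL,PR2}.

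The main general constraint, used in both \cite{S26} and \cite{ZZ}, is that the Bakry-\'Emery tensor $\Rc+\N^2f=\frac14H^2$ is nonnegative. The results above might suggest that the equations are far more restrictive than this inequality. Our main result is that, if one allows a product with a Lie group, the strict inequality is already sufficient.

\begin{thm}\label{t:main}
Let $(N,g_0)$ be a closed Riemannian manifold, and let $f_0\in C^\infty(N)$ satisfy
\[
\Rc_{g_0}+\N^2f_0>0.
\]
Given $j\in\mathbb N$ and $\eta>0$, there exist a Lie group $G=\SU(2^q)\times\SU(2)^{q'}$, a metric $g$ and a function $f$ on $N$, and a steady soliton $(\hat g,H,\hat f)$ on $N\times G$ with $[H]\neq0$, such that the following hold.
\begin{enumerate}
\item The projection $(N\times G,\hat g)\to(N,g)$ is a Riemannian submersion for which the slices $N\times\{\mathrm{pt}\}$ are horizontal. The measure $e^{-\hat f}dV_{\hat g}$ is the product of $e^{-f}dV_g$ and Haar measure.
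\item $\|g-g_0\|_{C^j}+\|f-f_0\|_{C^j}<\eta$.
\item Every eigenfunction of the weighted Laplacian $-\Delta_{\hat f}$ with eigenvalue at most $\eta^{-1}$ is pulled back from $N$.
\end{enumerate}
\end{thm}

\begin{rmk}
\begin{enumerate}
\item The curvature hypothesis is necessary up to strictness. By Lott's submersion theorem (\cite{Lott}, Theorem 2), the base of any soliton satisfying (1) has $\Rc+\N^2f\geq0$. Thus the $C^\infty$ closure of the set of such bases contains $\{\Rc+\N^2f>0\}$ and is contained in $\{\Rc+\N^2f\ge0\}$.
\item No symmetry, special holonomy or closeness to an Einstein metric is assumed. By (3), the geometry of $N$ is visible intrinsically in the soliton, where it determines the bottom of the spectrum.
\item We do not assume $N$ is connected. Hence finitely many weighted metrics can be approximated at once, using the same group $G$ and the same class $[H]\in H^3(G,\R)$.
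\item The dimension of $G$ depends on all of the data, and we do not estimate it. In particular, the theorem does not address the conjecture in \cite{S26} that the solitons of \cite{S19} are the only ones with $H \neq 0$ in dimensions $3$ and $4$. We also do not claim that our solitons are pluriclosed.
\end{enumerate}
\end{rmk}

Both parts of the proof concern the system
\begin{equation}\label{f:coupled}
\Rc+\N^2f=\sum_a dy_a\otimes dy_a,\qquad \Delta_fy=\N V(y),
\end{equation}
for a weighted metric on $N$ and a map $y:N\to\R^K$, where $V$ is a function on $\R^K$. The first part is algebraic. To a finite graph we associate a Lie group $G$ and a family of generalized metrics on $G$ with one parameter for each vertex. When the parameters vary over $N$, the soliton equations on $N\times G$ reduce exactly to \eqref{f:coupled}, with an explicit potential. Using large graphs we approximate every potential
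\begin{equation}\label{f:competition}
W(y)=\tfrac14\sum_{a,b}M_{ab}y_a^2y_b^2-\tfrac13\sum_a\beta_ay_a^3,\qquad M_{ab}=M_{ba}\geq0,\quad\beta_a>0.
\end{equation}
We call these \emph{competition potentials}.

The second part solves \eqref{f:coupled} for some competition potential. We regard $\Rc_{g_0}+\N^2f_0$ as a Riemannian metric and embed it isometrically in Euclidean space. By the Bianchi identity, this embedding solves \eqref{f:coupled} for some smooth $V$, and we arrange that the solution is nondegenerate. We then add variables in which the potential is very convex. This replaces $V$ first by a cubic polynomial and then by a competition potential, and the nondegenerate solution persists at each step.

\begin{rmk}
Several ingredients are adapted from earlier work. The curvature formula in Lemma \ref{l:ricci} is due to \v Severa and Valach \cite{SV}. The reduction in \S\ref{ss:ansatz} is a case of the generalized Scherk-Schwarz reduction on group manifolds \cite{BPS}. For a graph with one vertex it gives the current-current deformation with unequal levels studied by Georgiou and Sfetsos \cite{GS}. The functional behind \eqref{f:coupled} is that of Perelman \cite{Perelman} and List \cite{List}, with a potential added. Our use of the Bianchi identity extends the observation of DeTurck and Koiso \cite{DK} that the identity map $(N,g)\to(N,\Rc_g)$ is harmonic. Tao \cite{Tao} used Nash's theorem to design potentials in a similar spirit, in his work on universality of potential well dynamics.
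\end{rmk}

Known constructions of positively curved metrics now give many topological types of solitons.

\begin{cor}\label{c:main}
If a closed manifold $N$ admits a metric of positive Ricci curvature, then $N\times G$ admits a steady soliton with $H\neq0$ for some compact simply connected Lie group $G$. The conclusion holds in particular for all Fano manifolds, all connected sums $\#^k\mathbb{CP}^2\#^l\overline{\mathbb{CP}}{}^2$, and all closed simply connected spin $5$-manifolds.
\end{cor}

For instance, $\#^k\mathbb{CP}^2$ with $k\ge5$ is a factor of a steady soliton, although by the Hitchin-Thorpe inequality it has no Einstein metric.

The paper is organized as follows. In \S\ref{s:background} we fix conventions and recall the generalized geometry we need. In \S\ref{s:graphs} we construct the reduction associated to a graph. In \S\ref{s:coupled} we develop the perturbation theory of \eqref{f:coupled}. In \S\ref{s:existence} we construct the potentials and prove the main results.

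\section{Background}\label{s:background}

We write $\Rc_f=\Rc+\N^2f$, $\divg_f=\divg-i_{\N f}$ and $\Delta_f=\Delta-\N_{\N f}$. For a map $y$ into Euclidean space we put $dy^2=\sum_ady_a\otimes dy_a$. We will use the standard identities
\begin{gather}\label{f:bianchi}
\begin{split}
\divg_f\Rc_f&=\tfrac12d\left(R+2\Delta f-|\N f|^2\right),\\
\divg_f(dy^2)&=\IP{\Delta_fy,dy}+\tfrac12d|dy|^2,\\
\divg_f(L_Yg)&=\Delta_fY+\N\divg_fY+\Rc_f(Y).
\end{split}
\end{gather}

\subsection{Generalized metrics}

See \cite{GFS,Hitchin} for the material in this subsection. Let $H_0$ be a closed three-form on a manifold $M$. The bundle $E=TM\oplus T^*M$ has a projection $\pi:E\to TM$, a pairing and a bracket,
\begin{align*}
\IP{X+\alpha,Y+\beta}&=\alpha(Y)+\beta(X),\\
[X+\alpha,Y+\beta]&=[X,Y]+L_X\beta-i_Yd\alpha+i_Yi_XH_0.
\end{align*}
A \emph{generalized metric} is an orthogonal splitting $E=V_+\oplus V_-$ into a positive and a negative definite subbundle. Equivalently, $V_\pm$ is the graph of $b\pm g$ for a Riemannian metric $g$ and a two-form $b$. Put $H=H_0+db$, and let $\N^+=\N+\frac12g^{-1}H$ be the Bismut connection. The map $\pi$ identifies $(V_\pm,\IP{\cdot,\cdot})$ with $(TM,\pm2g)$, and Hitchin's formula states that
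\begin{equation}\label{f:hitchin}
\N^+_{\pi v}\pi u=\pi[v,u]_+\qquad\text{for } u\in\Gamma(V_+),\ v\in\Gamma(V_-).
\end{equation}

Choose local frames $e_a$ of $V_+$ and $e_\alpha$ of $V_-$ with $\IP{e_a,e_b}=\delta_{ab}$ and $\IP{e_\alpha,e_\beta}=-\delta_{\alpha\beta}$. Capital indices run over both frames. Given $f\in C^\infty(M)$, set
\[
D_A=\pi e_A,\qquad\kappa_A=\divg_fD_A,\qquad T_{ABC}=T(e_A,e_B,e_C)=\IP{[e_A,e_B],e_C}.
\]
Since the frame has constant inner products, $T_{ABC}$ is totally skew. The functions $\kappa_A$ depend on $(g,f)$ only through the measure $e^{-f}dV_g$.

\begin{lemma}[cf.\ \cite{SV}]\label{l:ricci}
The tensor $\RR=\Rc_f-\frac14H^2-\frac12(d^*H+i_{\N f}H)$ satisfies
\begin{equation}\label{f:ricci}
\RR(D_\beta,D_a)=\sum_c(D_c+\kappa_c)T_{\beta ac}-D_\beta\kappa_a-\sum_{c,\gamma}T_{ac\gamma}T_{\beta c\gamma}.
\end{equation}
In particular, $(g,H,f)$ is a steady soliton if and only if the right side vanishes for all $a,\beta$.
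\end{lemma}

\begin{proof}
The Ricci tensor of $\N^+$ is $\Rc^+=\Rc-\frac14H^2-\frac12d^*H$, so $\RR=\Rc^++\N^+df$. Identify $V_+$ with $TM$, and let $Y=D_\beta$ and $Z=D_a$. By definition,
\[
\Rc^+(Y,Z)=\sum_c\IP{\N^+_{D_c}\N^+_YZ-\N^+_Y\N^+_{D_c}Z-\N^+_{[D_c,Y]}Z,e_c}.
\]
By \eqref{f:hitchin} we have $[D_c,Y]=\pi[e_c,e_\beta]_--\N^+_YD_c$. The trace of $\N^+Z$ is $\divg Z$. After applying the Leibniz rule to the middle term, the two terms containing $\N_Y^+e_c$ cancel, because $\IP{\N^+_Ye_c,e_d}$ is skew. Hence
\[
\Rc^+(Y,Z)=\divg\N^+_YZ-Y\divg Z-\sum_c\IP{[[e_c,e_\beta]_-,e_a],e_c}.
\]
Adding $(\N^+_Ydf)(Z)$ replaces $\divg$ by $\divg_f$ in both places. Now substitute $\N^+_YZ=\sum_cT_{\beta ac}D_c$ and $[e_c,e_\beta]_-=\sum_\gamma T_{\beta c\gamma}e_\gamma$.
\end{proof}

\subsection{Compact Lie groups}

Let $G$ be a compact semisimple Lie group with a bi-invariant metric $B$, and let $H_0=-\frac12B([\cdot,\cdot],\cdot)$. This is a closed three-form with nonzero cohomology class. For $\xi\in\mathfrak g$, let $\xi^L$ and $\xi^R$ be its left- and right-invariant extensions, and set
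\[
\xi^+=\xi^L+\tfrac12B(\xi^L,\cdot),\qquad\xi^-=-\xi^R+\tfrac12B(\xi^R,\cdot).
\]
These sections trivialize $TG\oplus T^*G$. The Maurer-Cartan equations give (cf.\ \cite{ABM})
\begin{equation}\label{f:double}
\IP{\xi^\pm,\zeta^\pm}=\pm B(\xi,\zeta),\quad\IP{\xi^+,\zeta^-}=0,\quad[\xi^\pm,\zeta^\pm]=[\xi,\zeta]^\pm,\quad[\xi^+,\zeta^-]=0.
\end{equation}
The vector fields $\pi\xi^\pm$ preserve Haar measure.

\section{Reduction of the soliton equations}\label{s:graphs}

\subsection{The ansatz}\label{ss:ansatz}

Fix $(G,B)$ as above, and two orthonormal bases $(\xi_i)_{i\in I}$ and $(\zeta_i)_{i\in I}$ of $\mathfrak g$. Put
\[
C^+_{ijk}=B([\xi_i,\xi_j],\xi_k),\qquad C^-_{ijk}=-B([\zeta_i,\zeta_j],\zeta_k).
\]
Let $(N,g,f)$ be a closed weighted manifold, and let $\theta_i\in C^\infty(N)$ for $i\in I$. We abbreviate $c_i=\cosh\theta_i$ and $s_i=\sinh\theta_i$. Pull $H_0$ back to $M=N\times G$. Given a local orthonormal frame $X_\mu$ on $N$, define \emph{horizontal} and \emph{vertical} sections of $E$ by
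\begin{align*}
e_\mu&=\tfrac1{\sqrt2}(X_\mu+X_\mu^\flat),& e_i&=c_i\xi_i^++s_i\zeta_i^-,\\
\bar e_\mu&=\tfrac1{\sqrt2}(X_\mu-X_\mu^\flat),&\bar e_i&=s_i\xi_i^++c_i\zeta_i^-.
\end{align*}
The unbarred sections are an orthonormal frame of a positive subbundle $V_+$, and the barred sections are one of $V_-=V_+^\perp$. This generalized metric determines a pair $(\hat g,H)$ with $[H]=[H_0]\neq0$. We define $\hat f$ by requiring $e^{-\hat f}dV_{\hat g}$ to be the product of $e^{-f}dV_g$ and Haar measure. The vectors $X_\mu$ and $\sqrt2\,\pi e_i$ form a $\hat g$-orthonormal frame, and the $\pi e_i$ are tangent to $G$. Thus item (1) of Theorem \ref{t:main} holds by construction.

\begin{prop}\label{p:reduction}
The triple $(\hat g,H,\hat f)$ is a steady soliton if and only if $\Rc_f=\sum_id\theta_i\otimes d\theta_i$ on $N$ and, for all $i,j\in I$,
\begin{equation}\label{f:vertical}
\delta_{ij}\Delta_f\theta_i=2\sum_{k,l}\left(c_ic_ks_lC^+_{ikl}+s_is_kc_lC^-_{ikl}\right)\left(s_jc_ks_lC^+_{jkl}+c_js_kc_lC^-_{jkl}\right).
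\end{equation}
\end{prop}

\begin{proof}
We first list the functions $T_{ABC}$. With three horizontal entries they are those of $(N,g)$ with zero three-form. With exactly two horizontal entries they vanish. If $u$ is a horizontal element of the frame, then $[u,e_i]=d\theta_i(\pi u)\bar e_i$ and $[u,\bar e_i]=d\theta_i(\pi u)e_i$. Hence
\[
T(u,e_i,\bar e_j)=-\delta_{ij}d\theta_i(\pi u),\qquad T(u,e_i,e_j)=T(u,\bar e_i,\bar e_j)=0.
\]
The $\theta_i$ are constant on the fibers, so with three vertical entries $T$ is computed from \eqref{f:double} by trilinearity. In particular $T(w,e_k,\bar e_k)=0$ for vertical $w$, since $e_k\wedge\bar e_k=\xi_k^+\wedge\zeta_k^-$. The function $\kappa_A$ vanishes for vertical $e_A$, and is that of $(N,g,f)$ for horizontal $e_A$. All of these functions are constant on the fibers.

Now apply \eqref{f:ricci}. If $e_a$ and $e_\beta$ are both horizontal, we obtain the same expression on $N$, together with the terms having $(e_c,e_\gamma)=(e_k,\bar e_k)$. The result is $(\Rc_f-\sum_kd\theta_k\otimes d\theta_k)(D_\beta,D_a)$.

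Suppose exactly one of $e_a,e_\beta$ is horizontal. The first two terms of \eqref{f:ricci} then vanish. In the last sum, the factor containing this horizontal section is nonzero only if $e_c,e_\gamma$ are both horizontal or $(e_c,e_\gamma)=(e_k,\bar e_k)$. In both cases the other factor is zero. So the mixed components of $\RR$ vanish.

Finally let $e_a=e_i$ and $e_\beta=\bar e_j$. The first term of \eqref{f:ricci} is $\delta_{ij}\sum_\mu(D_\mu+\kappa_\mu)D_\mu\theta_i=\frac12\delta_{ij}\Delta_f\theta_i$, and the second is zero. Only vertical indices contribute to the last sum, which is $\sum_{k,l}T(e_i,e_k,\bar e_l)T(\bar e_j,e_k,\bar e_l)$. This is half the right side of \eqref{f:vertical}.
\end{proof}

\begin{lemma}\label{l:spectrum}
Suppose $|\theta_i|\leq1$ for all $i$, and let $\lambda_1$ be the first positive eigenvalue of $(G,B)$. Then every eigenfunction of $-\Delta_{\hat f}$ with eigenvalue less than $2e^{-2}\lambda_1$ is pulled back from $N$.
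\end{lemma}

\begin{proof}
By item (1) of Theorem \ref{t:main}, $\Delta_{\hat f}$ preserves the functions pulled back from $N$. It therefore preserves their orthogonal complement, the functions with zero Haar average on each fiber. For any function $\phi$,
\[
|d\phi|^2_{\hat g}=\sum_A(D_A\phi)^2\geq\sum_ie^{-2|\theta_i|}\left((\xi_i^L\phi)^2+(\zeta_i^R\phi)^2\right)\geq2e^{-2}|d_G\phi|_B^2.
\]
The claim follows from the Poincar\'e inequality on each fiber.
\end{proof}

\subsection{The group associated to a graph}

In general \eqref{f:vertical} is overdetermined. We next choose $G$ and the two bases so that the extra equations hold identically.

\begin{prop}\label{p:graph}
Let $\Gamma$ be a finite simple graph, let $\ell>0$, and let $r_v>0$ for each vertex $v$. There is a group $G=\SU(2^q)\times\prod_v\SU(2)$ with a bi-invariant metric $B$ such that the following holds. Suppose $(g,f)$ and functions $\theta_v$ on $N$ satisfy
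\begin{gather}\label{f:graph}
\begin{split}
\Rc_f&=3\sum_vd\theta_v\otimes d\theta_v,\\
\Delta_f\theta_v&=4s_v^2c_v^2\left[(\ell^2+r_v^2)s_vc_v-\ell r_v(c_v^2+s_v^2)\right]+4\ell^2s_vc_v\sum_{w\sim v}s_w^2.
\end{split}
\end{gather}
Then the ansatz of \S\ref{ss:ansatz} gives a steady soliton on $N\times G$, in which each $\theta_i$ is zero or one of the $\theta_v$. Moreover $\lambda_1(G,B)\geq\frac12\min(\ell^2,\min_vr_v^2)$.
\end{prop}

\begin{proof}
Introduce a set of \emph{sites} consisting of the edges of $\Gamma$, together with one or two private sites for each vertex. Let $S_v$ consist of the edges at $v$ and the private sites of $v$. We choose the number of private sites so that $|S_v|$ is odd. Let $q$ be the total number of sites.

Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. A \emph{string} is a tensor product, over the sites, of matrices from $\{1,\sigma_1,\sigma_2,\sigma_3\}$, not all equal to $1$. Two strings anticommute if they carry two different Pauli matrices at an odd number of sites, and in that case their product is $\pm\sqrt{-1}$ times a string. Otherwise they commute. The elements $\frac\ell2\sqrt{-1}\,P$, with $P$ a string, form an orthonormal basis of $\mathfrak{su}(2^q)$ for a multiple of the trace form. The bracket of two of them is either zero or $\pm\ell$ times a third. Give the copy of $\mathfrak{su}(2)$ belonging to $v$ the orthonormal basis $\frac{r_v}2\sqrt{-1}\,\sigma_p$, $p=1,2,3$. Together these choices define $B$ and an orthonormal basis $\mathcal B$ of $\mathfrak g$. On each simple factor $B$ is Einstein, with constant at least $\frac12\ell^2$ or $\frac12r_v^2$ respectively. The bound on $\lambda_1$ follows from the Lichnerowicz estimate.

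Let $P_{v,p}$ be the string equal to $\sigma_p$ on $S_v$ and to $1$ elsewhere. These strings have two properties.
\begin{enumerate}
\item[(a)] For fixed $v$ they pairwise anticommute, and the product of any two is a multiple of the third.
\item[(b)] For $v\neq w$, the strings $P_{v,p}$ and $P_{w,p'}$ anticommute exactly when $v\sim w$ and $p\neq p'$. Their product is nontrivial at private sites of both $v$ and $w$, so it is not a multiple of any $P_{u,p''}$.
\end{enumerate}
Take an index set $I$ of size $\dim\mathfrak g$ containing the pairs $(v,p)$. We call these indices \emph{active}, and we call the three indices belonging to one vertex a \emph{cell}. Put
\[
\xi_{(v,p)}=\tfrac\ell2\sqrt{-1}\,P_{v,p}\in\mathfrak{su}(2^q),\qquad\zeta_{(v,p)}=\tfrac{r_v}2\sqrt{-1}\,\sigma_p\in\mathfrak{su}(2)_v,
\]
and extend both arbitrarily to enumerations of $\mathcal B$ by $I$. After changing the sign of $\zeta_{(v,3)}$ if necessary, $C^+_{ikl}C^-_{ikl}=-\ell r_v$ when $\{i,k,l\}$ is the cell of $v$. Set $\theta_{(v,p)}=\theta_v$, and $\theta_i=0$ for inactive $i$. The first equation of Proposition \ref{p:reduction} then holds, and it remains to check \eqref{f:vertical}.

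Let $i\neq j$. The bracket of two basis vectors is a multiple of a single basis vector, so $C^+_{ikl}C^+_{jkl}=C^-_{ikl}C^-_{jkl}=0$. The terms containing both $C^+$ and $C^-$ carry the factor $s_ks_l$, so we may assume $k$ and $l$ are active. Then $C^-_{ikl}\neq0$ forces $\{i,k,l\}$ to be a cell, and (a) gives $C^+_{jkl}=0$. The same holds with $i$ and $j$ exchanged. Thus \eqref{f:vertical} holds for $i\ne j$.

Let $i=j$ be inactive. Then $s_i=0$, and the only remaining terms contain $s_ks_lC^-_{ikl}$. This vanishes, as just observed.

Finally let $i=j=(v,p)$. A pair $(k,l)$ contributes only if $C^-_{ikl}\neq0$, or if $l$ is active and $C^+_{ikl}\neq0$. The two pairs completing the cell of $v$ each contribute
\[
s_v^2c_v^2(\ell c_v-r_vs_v)(\ell s_v-r_vc_v)=s_v^2c_v^2\left[(\ell^2+r_v^2)s_vc_v-\ell r_v(c_v^2+s_v^2)\right]
\]
to the sum. By (b), the other pairs have $l=(w,p')$ with $w\sim v$ and $p'\neq p$, and have $k$ inactive. There are two such pairs for each neighbor $w$, and each contributes $\ell^2s_vc_vs_w^2$. So \eqref{f:vertical} is the second equation of \eqref{f:graph}.
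\end{proof}

\subsection{Large graphs}

\begin{prop}\label{p:large}
Let $W$ be a competition potential on $\R^K$. For all large integers $D$ there are a smooth function $W_D$ on $\R^K$ and a group $(G_D,B_D)$ as in Proposition \ref{p:graph}, with the following properties.
\begin{enumerate}
\item As $D\to\infty$, we have $W_D\to W$ in $C^\infty_{\mathrm{loc}}$ and $\lambda_1(G_D,B_D)\to\infty$.
\item Every solution $(g,f,y)$ of \eqref{f:coupled} with potential $W_D$ gives a steady soliton on $N\times G_D$ of the form in \S\ref{ss:ansatz}, with $|\theta_i|\leq|y|/D$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $W$ as in \eqref{f:competition}, and set
\[
d_{ab}=2\lfloor DM_{ab}/2\rfloor,\qquad\eps=\frac1{\sqrt3\,D},\qquad\ell=\frac{\sqrt{3D}}2,\qquad r_a=\frac{\beta_a\sqrt D}2.
\]
Let $\Gamma$ have vertex set $\{1,\dots,K\}\times\mathbb Z/D^2\mathbb Z$. Join $(a,t)$ to $(b,t')$ when $t-t'\in\{\pm1,\dots,\pm d_{ab}/2\}$. For large $D$ this is a simple graph in which each vertex of type $a$ has exactly $d_{ab}$ neighbors of type $b$. For $v=(a,t)$ put $r_v=r_a$ and $\theta_v=\eps y_a$.

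Since $3D^2\eps^2=1$, the system \eqref{f:graph} is \eqref{f:coupled} with potential
\[
W_D(y)=\eps^{-2}\sum_aU_a(\eps y_a)+\eps^{-2}\ell^2\sum_{a,b}d_{ab}\sinh^2(\eps y_a)\sinh^2(\eps y_b).
\]
Here $U_a(0)=0$, and $U_a'(\theta)=4s^2c^2[(\ell^2+r_a^2)sc-\ell r_a(c^2+s^2)]$ with $s=\sinh\theta$ and $c=\cosh\theta$. Our choices give
\[
4\ell r_a\eps=\beta_a,\qquad4\ell^2\eps^2d_{ab}=\frac{d_{ab}}D\to M_{ab},\qquad4(\ell^2+r_a^2)\eps^2=\frac{3+\beta_a^2}{3D}\to0.
\]
Also $\eps^{-1}\sinh(\eps y_a)\to y_a$ and $\cosh(\eps y_a)\to1$ in $C^\infty_{\mathrm{loc}}$. Hence $W_D\to W$. Finally, $\ell$ and the $r_a$ tend to infinity, and therefore so does $\lambda_1$.
\end{proof}

\section{Perturbation theory for the reduced system}\label{s:coupled}

From now on $(N,g_0,f_0)$ and $j$ are as in Theorem \ref{t:main}.

\subsection{The reference embedding}

Recall that a map $x$ into Euclidean space is \emph{free} if, in local coordinates, the vectors $\partial_\mu x$ and $\partial_\mu\partial_\nu x$ with $\mu\le\nu$ are linearly independent at each point.

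\begin{lemma}\label{l:nash}
There is a free embedding $x_0:N\to\R^k$, for some $k$, such that $|x_0|$ is a constant $\varrho$ and $dx_0^2=\Rc_{g_0}+\N^2f_0$.
\end{lemma}

\begin{proof}
Composing any Euclidean embedding with $u\mapsto(u_a,u_au_b)$ gives a free embedding $\phi$. Appending components preserves this property. After appending $(C-|\phi|^2)^{1/2}$ for a large $C$ and rescaling, we may assume that $|\phi|$ is constant and that $\Rc_{g_0}+\N^2f_0-d\phi^2$ is a Riemannian metric. By Nash's theorem \cite{Nash}, every smooth metric on a closed manifold equals $d\psi^2$ for some smooth map $\psi$ into a Euclidean space. Apply this to the metric just found, and take $x_0=(\phi,\cos\psi_a,\sin\psi_a)$.
\end{proof}

\subsection{Gauge fixing}

A \emph{potential} will mean a smooth function $V$ on $\R^k\times\R^l$ for some $l\geq0$. For a map $y:N\to\R^k\times\R^l$, we always denote its first component by $x$. Define
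\[
\EE_f(g,y)=\left(-2(\Rc_f-dy^2),\ \Delta_fy-\N V(y)\right),\qquad\GG Y=(L_Yg,\ Yy).
\]
On variations $(h,\phi)$ of $(g,y)$ we use the inner product with squared norm
\begin{equation}\label{f:ip}
\int_N\left(\tfrac12|h|^2+2|\phi|^2\right)e^{-f}dV_g.
\end{equation}
The adjoint of $\GG$ is then $\GG^*(h,\phi)=-\divg_fh+2\IP{\phi,\N y}$. From the definitions and \eqref{f:bianchi},
\begin{equation}\label{f:identities}
\EE_{f+\psi}=\EE_f-\GG\N\psi,\qquad\GG^*\EE_f=\N\left(R+2\Delta f-|\N f|^2-|dy|^2-2V(y)\right).
\end{equation}

Define $f(g)$ by $e^{-f(g)}dV_g=e^{-f_0}dV_{g_0}$. Let $\GG_0^*$ be the operator $\GG^*$ at $(g_0,f_0,x_0)$. The \emph{gauge-fixed system} for $(g,y)$ is
\begin{equation}\label{f:gauged}
\EE_{f(g)}(g,y)-\GG X=0,\qquad X=\GG_0^*(g-g_0,x-x_0).
\end{equation}

\begin{lemma}\label{l:ungauge}
Let $(g,y)$ be a smooth solution of \eqref{f:gauged}, with $y$ an immersion. Then $X=\N\psi$ for some function $\psi$, and $(g,f(g)+\psi,y)$ solves \eqref{f:coupled}.
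\end{lemma}

\begin{proof}
We follow Perelman's argument for steady solitons. On each component of $N$, let $e^{-f/2}$ be a positive first eigenfunction of $-4\Delta+R-|dy|^2-2V(y)$. Put $\psi=f-f(g)$. By \eqref{f:identities} we have $\EE_f=\GG(X-\N\psi)$ and $\GG^*\EE_f=0$, where the adjoint is taken with weight $e^{-f}$. Hence $\EE_f=\GG(X-\N\psi)=0$. Since $y$ is an immersion, $\GG$ is injective.
\end{proof}

The variation of $f(g)$ in the direction $h$ is $\frac12\tr h$. So the second order part of the linearization of $-2\Rc_{f(g)}$ is $\Delta h-L_{\divg h}g$. At $g=g_0$ the term $-L_Xg$ cancels the second summand, and the linearization of \eqref{f:gauged} has principal part $\Delta$. The principal symbol depends only on the value of $g$. Hence the system is strongly elliptic, with index zero, when $g$ is $C^0$ close to $g_0$.

Write $\|\cdot\|_m$ for the norm of the Sobolev space $H^m$. Fix an integer $m>\dim N+j+2$. Fix also $\delta>0$ so small that
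\begin{equation}\label{f:close}
\|g-g_0\|_{m+2}+\|x-x_0\|_{m+2}<\delta
\end{equation}
implies that $g$ is a metric, $x$ is an immersion, and \eqr{} the system \eqref{f:gauged} is strongly elliptic. The left side of \eqref{f:gauged} is a smooth map from this open subset of $H^{m+2}$ to $H^m$. Its zeros are smooth by elliptic regularity.

\begin{defn}
A potential is \emph{admissible} if \eqref{f:gauged} has a solution satisfying \eqref{f:close} at which the linearization $H^{m+2}\to H^m$ is invertible.
\end{defn}

\begin{lemma}\label{l:open}
Suppose $V$ is admissible and $V_i\to V$ in $C^\infty_{\mathrm{loc}}$. Then $V_i$ is admissible for large $i$, and the corresponding solutions may be chosen to converge in $H^{m+2}$.
\end{lemma}

\begin{proof}
This is the implicit function theorem.
\end{proof}

\subsection{Adding variables}

The next result says that we may add variables in which the potential has a sharp minimum.

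\begin{prop}\label{p:stiff}
Let $V(y)$ be admissible. Let $z$ range over a Euclidean space, and define $V_\eps(y,z)$ in one of the following ways.
\begin{enumerate}
\item $V_\eps=\eps^{-1}Q(z)+P(y,z,\eps)$, where $Q$ is a positive definite quadratic form, $P$ is smooth, and $P(y,0,0)=V(y)$.
\item $V_\eps=P(y,\eps^{-1/2}z)$, where $P$ is smooth, and there is a smooth map $\zeta(y)$ such that $P=V$, $\partial_zP=0$ and $\partial_z^2P>0$ at every point $(y,\zeta(y))$.
\end{enumerate}
Then $V_\eps$ is admissible for all small $\eps>0$.
\end{prop}

\begin{proof}
In case (1) put $\zeta=0$ and $Z=\N Q+\eps\,\partial_zP$. In case (2) substitute $\eps^{1/2}z$ for $z$, and put $Z=\partial_zP$. Write $w=(g,y)$ and $\Delta_w=\Delta_{f(g)}-X$. After multiplying the equation for $z$ by a constant, \eqref{f:gauged} takes the form
\[
\Phi_\eps(w,z):=\left(\Psi(w,z,\eps),\ \eps\Delta_wz-Z(y,z,\eps)\right)=0.
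\]
Here $\Psi$ consists of the equations for $g$ and $y$. It is smooth up to $\eps=0$ and involves at most one derivative of $z$. In both cases we have $Z(y,\zeta(y),0)=0$, and $w\mapsto\Psi(w,\zeta(y),0)$ is the gauge-fixed operator for $V$.

Let $w_*=(g_*,y_*)$ be a solution for $V$ with invertible linearization, and put $z_*=\zeta(y_*)$. Then $A=\partial_zZ(y_*,z_*,0)$ is a smooth field of positive definite symmetric matrices. We claim that $A_\eps=A-\eps\Delta_{w_*}$ satisfies
\begin{equation}\label{f:resolvent}
\|z\|_i+\eps\|z\|_{i+2}\leq C_i\|A_\eps z\|_i
\end{equation}
for every integer $i\ge0$, uniformly for small $\eps$. Indeed, pairing $A_\eps z$ with $z$ and integrating by parts gives $\|z\|_0\leq C\|A_\eps z\|_0$. The elliptic estimate applied to $\eps\Delta_{w_*}z=Az-A_\eps z$ then gives the case $i=0$. The commutator of $A_\eps$ with $i$ derivatives, applied to $z$, is bounded in $L^2$ by $C(\|z\|_{i-1}+\eps\|z\|_{i+1})$. So \eqref{f:resolvent} follows by induction.

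Since $A_\eps$ has index zero, it is invertible. We have $A_\eps^{-1}-A^{-1}=\eps A^{-1}\Delta_{w_*}A_\eps^{-1}$. Interpolating between the two terms of \eqref{f:resolvent} with $i=m+2$, we obtain
\begin{equation}\label{f:resolvent2}
\|(A_\eps^{-1}-A^{-1})\phi\|_{m+1}\leq C\eps\|A_\eps^{-1}\phi\|_{m+3}\leq C\eps^{1/2}\|\phi\|_{m+2}.
\end{equation}

Now regard $\Phi_\eps$ as a map from $H^{m+2}\times H^{m+3}$ to $H^m\times H^{m+1}$, and give the domain the norm
\[
\|w\|_{m+2}+\|z\|_{m+1}+\eps\|z\|_{m+3}.
\]
The spaces $H^m$ and $H^{m+1}$ are algebras, and the coefficients of $\Delta_w$ involve at most one derivative of $w$. Hence the second derivative of $\Phi_\eps$ is bounded, uniformly in $\eps$, on a ball of fixed radius about $(w_*,z_*)$. Also $\Phi_\eps(w_*,z_*)=O(\eps)$. Up to an error of operator norm $O(\eps)$, the derivative at this point is
\[
\begin{pmatrix}\Psi_w&\Psi_z\\-Z_w&-A_\eps\end{pmatrix},
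\]
where the partial derivatives are taken at $(w_*,z_*,0)$. Here $\Psi_z:H^{m+1}\to H^m$ and $Z_w:H^{m+2}\to H^{m+2}$ are bounded.

By \eqref{f:resolvent2}, the Schur complement $\Psi_w-\Psi_zA_\eps^{-1}Z_w$ converges in operator norm to $\Psi_w-\Psi_zA^{-1}Z_w$. This limit is the linearization of $\Psi(w,\zeta(y),0)$ at $w_*$, so it is invertible. Together with \eqref{f:resolvent}, this shows that the derivative of $\Phi_\eps$ has a uniformly bounded inverse.

The contraction mapping principle now gives a zero of $\Phi_\eps$ within $O(\eps)$ of $(w_*,z_*)$, at which the derivative is still invertible. For small $\eps$ this zero satisfies \eqref{f:close}. The linearization there is elliptic of index zero and has no smooth kernel, so it is also invertible from $H^{m+2}$ to $H^m$.
\end{proof}

\section{Existence proofs}\label{s:existence}

Our goal is to find an admissible competition potential. We pass through cubic polynomials, meaning polynomials of degree at most three.

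\subsection{An approximation lemma}

Let $\CC$ be the convex cone of functions on $\R^k$ of the form
\begin{equation}\label{f:cone}
P_0(x)-\tfrac23\sum_iq_i(x)^{3/2},
\end{equation}
where the sum is finite, $P_0$ is a cubic polynomial, and the $q_i$ are everywhere positive polynomials of degree at most two. Let $\overline\CC$ be its closure in $C^\infty_{\mathrm{loc}}$.

\begin{lemma}\label{l:ridge}
If $V\in C_c^\infty(\R^k)$, then $V-\Lambda|x|^4\in\overline\CC$ for all sufficiently large $\Lambda$.
\end{lemma}

\begin{proof}
Fourier inversion in polar coordinates gives
\[
V(x)=\int_{S^{k-1}}\sigma_\omega(\omega\cdot x)\,d\omega,\qquad\sigma_\omega(t)=\operatorname{Re}\int_0^\infty\widehat V(r\omega)e^{\sqrt{-1}\,rt}r^{k-1}\,dr.
\]
The function $\sigma_\omega(t)$ is smooth in $(\omega,t)$, and its fourth derivative in $t$ is uniformly bounded. Also, $|x|^4$ is a positive multiple of $\int(\omega\cdot x)^4d\omega$. Thus for large $\Lambda$,
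\[
V-\Lambda|x|^4=-\int_{S^{k-1}}\chi_\omega(\omega\cdot x)\,d\omega\qquad\text{with }\chi_\omega''''\geq0.
\]
Riemann sums for this integral converge in $C^\infty_{\mathrm{loc}}$. It therefore suffices to show that $-\chi(\omega\cdot x)\in\overline\CC$ whenever $\chi$ is smooth and $\chi''''\geq0$.

Fix a bounded interval, and choose a nonnegative $\nu\in C_c^\infty(\R)$ equal to $\frac1{12}\chi''''$ on it. The fourth derivative of $|t|^3$ is $12$ times the Dirac mass, so $\chi-\nu*|t|^3$ is a cubic polynomial on the interval. As $\eps\to0$, the functions $\nu*(\eps^2+t^2)^{3/2}$ converge to $\nu*|t|^3$ in $C^\infty_{\mathrm{loc}}$. Each of these is in turn a limit of Riemann sums $\sum_ia_i(\eps^2+(t-t_i)^2)^{3/2}$ with $a_i>0$. Setting $t=\omega\cdot x$ finishes the proof, since the interval was arbitrary.
\end{proof}

\subsection{A nondegenerate solution}

\begin{prop}\label{p:first}
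There is an admissible potential in $\overline\CC$.
\end{prop}

\begin{proof}
In this proof all operators are those of $(g_0,f_0,x_0)$, and we write $f=f_0$. Since $dx_0^2=\Rc_f$, the first two identities in \eqref{f:bianchi} give
\[
\IP{\Delta_fx_0,dx_0}=du,\qquad u=\tfrac12\left(R+2\Delta f-|\N f|^2-|dx_0|^2\right).
\]
Choose $V_0\in C^\infty_c(\R^k)$ such that
\[
V_0(x_0(p)+n)=u(p)+\IP{\Delta_fx_0(p),n}
\]
for all small normal vectors $n$ at $x_0(p)$. Comparing tangential and normal parts, we see that $\Delta_fx_0=\N V_0(x_0)$. Choose also $V_1\in C^\infty_c(\R^k)$ which near $x_0(N)$ is half the squared distance to $x_0(N)$. Set
\[
V^\tau=V_0+\tau V_1-\Lambda(|x|^2-\varrho^2)^2.
\]
By Lemma \ref{l:ridge} and convexity of $\overline\CC$, we can fix $\Lambda$ so that $V^\tau\in\overline\CC$ for all $\tau\in[0,1]$. The last two terms have zero gradient along $x_0(N)$. So $(g_0,x_0)$ solves \eqref{f:gauged} with potential $V^\tau$, for every $\tau$. We will show that the linearization $\LL_\tau$ at this solution is invertible for some $\tau\in[0,1]$.

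The operator $\EE_{f(g)}(g,x)$ is the gradient, with respect to \eqref{f:ip}, of the functional
\[
\int_N\left(R_g+|\N f(g)|_g^2-|dx|_g^2-2V^\tau(x)\right)e^{-f_0}dV_{g_0};
\]
see \cite[\S1]{Perelman}. Its linearization $\mathcal H_\tau$ at the critical point $(g_0,x_0)$ is therefore formally self-adjoint. So is the elliptic operator $\LL_\tau=\mathcal H_\tau-\GG\GG^*$. Moreover
\[
\LL_\tau=\LL_0-\tau\Pi,\qquad\Pi(h,\phi)=(0,\phi^\perp),
\]
where $\phi^\perp$ is the component of $\phi$ normal to $x_0(N)$.

Next we compute $\LL_\tau\GG Y$. Let $\varphi_t$ be the flow of $Y$. The pullback of $(g_0,f_0,x_0)$ by $\varphi_t$ solves \eqref{f:coupled}, while
\[
f(\varphi_t^*g_0)=\varphi_t^*f_0+t\divg_fY+O(t^2).
\]
So \eqref{f:identities} gives $\mathcal H_\tau\GG Y=-\GG\N\divg_fY$. By \eqref{f:bianchi} and $dx_0^2=\Rc_f$, we have $\GG^*\GG Y=-\Delta_fY-\N\divg_fY+\Rc_f(Y)$. Hence
\begin{equation}\label{f:LG}
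\LL_\tau\GG Y=\GG\left(\Delta_fY-\Rc_f(Y)\right).
\end{equation}

We claim that $\ker\LL_0\cap\ker\Pi=0$. An element of $\ker\Pi$ can be written as $\GG Y+(h,0)$. The second component of $\LL_0\GG Y$ is tangential by \eqref{f:LG}. The second component of $\LL_0(h,0)$ equals $-h^{\mu\nu}\N_\mu\N_\nu x_0$ up to tangential terms. If the sum of these two vanishes, then $h=0$ because $x_0$ is free. Now \eqref{f:LG} gives $\Delta_fY=\Rc_f(Y)$. Since $\Rc_f>0$, integration by parts gives $Y=0$, which proves the claim.

Finally, complexify and take $\tau\in\mathbb C\setminus\R$. If $\LL_\tau v=0$, then taking the imaginary part of $\IP{\LL_\tau v,v}$ gives $\Pi v=0$. Then $\LL_0v=0$, and so $v=0$. Thus $\LL_\tau$ is invertible for nonreal $\tau$. By the analytic Fredholm theorem it is invertible for all $\tau$ outside a discrete subset of $\mathbb C$.
\end{proof}

\begin{cor}\label{c:cubic}
There is an admissible cubic polynomial.
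\end{cor}

\begin{proof}
By Proposition \ref{p:first} and Lemma \ref{l:open}, some function of the form \eqref{f:cone} is admissible. Apply Proposition \ref{p:stiff}(2) to it, with
\[
P(x,z)=P_0(x)+\sum_i\left(\tfrac13z_i^3-z_iq_i(x)\right),\qquad\zeta_i=q_i^{1/2}.\qedhere
\]
\end{proof}

\subsection{From cubic polynomials to competition potentials}

\begin{prop}\label{p:competition}
There is an admissible potential which, in suitable affine orthonormal coordinates, is a competition potential.
\end{prop}

\begin{proof}
Let $V$ be an admissible cubic polynomial, defined on a Euclidean space $F$. We will construct competition potentials which, near the distant point $\eps^{-1}(1,\dots,1)$, have the form in Proposition \ref{p:stiff}(1).

Cubes of linear forms span the space of cubic forms. So we can choose finitely many orthonormal bases of $F^*$ whose members $\lambda_1,\dots,\lambda_J$ have cubes spanning this space. Differentiating, we see that the $\lambda_i^2$ span the quadratic forms and the $\lambda_i$ span the linear forms. Let $\iota:F\to\R^K$, with $K=4J$, be the linear map with components $\pm\kappa\lambda_i$ and $\pm2\kappa\lambda_i$. For a suitable constant $\kappa>0$ it is an isometric embedding. Its image is orthogonal to $\mathbf 1=(1,\dots,1)$.

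Call $p\in\R^K$ a \emph{relation} if its entries are nonnegative with sum $1$, and $p\perp\iota(F)$. For $u\in\R^K$ and $d\geq1$, write $S_d^p(u)=\sum_ap_au_a^d$. Since $\mathbf 1\in\iota(F)^\perp$, this subspace has a basis of relations whose entries are all positive. In addition, for each $i$ and each sign, consider the vector with entry $\frac13$ in the position of $\pm2\kappa\lambda_i$, entry $\frac23$ in the position of $\mp\kappa\lambda_i$, and zeros elsewhere. It is a relation, and it satisfies $S_3^p\circ\iota=\pm2\kappa^3\lambda_i^3$. Every cubic form on $F$ is a nonnegative combination of these.

Give weight $1$ to each relation in the basis, and then add relations of the second kind with suitable weights. In this way we obtain a finite family of relations $p$, with weights $w_p>0$, such that
\[
\tfrac13\sum_pw_pS_3^p\circ\iota
\]
is the homogeneous part of $V$ of degree three. The quadratic form $Q=\sum_pw_p(S_1^p)^2$ is nonnegative, and its kernel is exactly $\iota(F)$. We can also choose real numbers $A_a,B_a$ so that
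\[
P(u)=\sum_pw_p\left(S_1^pS_2^p+\tfrac13S_3^p\right)(u)+\sum_a\left(A_au_a^2+B_au_a\right)
\]
satisfies $P\circ\iota=V-V(0)$.

For $y\in\R^K$ and $\eps>0$, put $\rho=\eps y$ and define
\begin{align*}
W^\eps(y)={}&\eps^{-3}\sum_pw_p\left(\tfrac14S_2^p(\rho)^2+\tfrac14S_4^p(\rho)-\tfrac23S_3^p(\rho)\right)\\
&+\eps^{-2}\sum_aA_a\left(\tfrac12\rho_a^4-\tfrac23\rho_a^3\right)+\eps^{-1}\sum_a\tfrac13B_a\rho_a^3.
\end{align*}
The coefficients of $\rho_a^2\rho_b^2$ with $a\neq b$ are nonnegative. Some relation in our family has all entries positive. So in the first line every $\rho_a^4$ has a positive coefficient and every $\rho_a^3$ has a negative one, and for small $\eps$ these dominate the coefficients in the second line. Thus $W^\eps$ is a competition potential for small $\eps$.

Now substitute $y=\eps^{-1}\mathbf 1+u$, so that $\rho_a=1+\eps u_a$. With $S_d=S_d^p(u)$, direct expansion gives
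\begin{align*}
\tfrac14S_2^p(\rho)^2+\tfrac14S_4^p(\rho)-\tfrac23S_3^p(\rho)&=-\tfrac16+\eps^2S_1^2+\eps^3\left(S_1S_2+\tfrac13S_3\right)+\tfrac14\eps^4\left(S_2^2+S_4\right),\\
\tfrac12\rho_a^4-\tfrac23\rho_a^3&=-\tfrac16+\eps^2u_a^2+\tfrac43\eps^3u_a^3+\tfrac12\eps^4u_a^4,\\
\tfrac13\rho_a^3&=\tfrac13+\eps u_a+\eps^2u_a^2+\tfrac13\eps^3u_a^3.
\end{align*}
Hence, up to an additive constant,
\[
W^\eps(\eps^{-1}\mathbf 1+u)=\eps^{-1}Q(u)+P(u)+\eps P_1(u,\eps),
\]
where $P_1$ is a polynomial. Additive constants do not affect \eqref{f:gauged}. Using the orthogonal splitting $\R^K=\iota(F)\oplus\iota(F)^\perp$, we conclude from Proposition \ref{p:stiff}(1) that this potential is admissible for small $\eps$.
\end{proof}

\subsection{Main proofs}

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $\delta$ as in \S\ref{s:coupled}. Let $W$ be the admissible competition potential given by Proposition \ref{p:competition}, and let $W_D$ and $G_D$ be as in Proposition \ref{p:large}. By Lemma \ref{l:open}, for all large $D$ the system \eqref{f:gauged} with potential $W_D$ has a smooth solution $(g,y)$ satisfying \eqref{f:close}. Moreover $\sup|y|$ is bounded independently of $D$.

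By Lemma \ref{l:ungauge}, $(g,f,y)$ solves \eqref{f:coupled} with $f=f(g)+\psi$, where $\N\psi=X$. We normalize $\psi$ to have zero average on each component of $N$. By \eqref{f:close} we have $\|X\|_{m+1}\leq C\delta$, and hence
\[
\|g-g_0\|_{C^j}+\|f-f_0\|_{C^j}\leq C\delta,
\]
with $C$ depending only on $g_0,f_0,x_0$ and $m$. Thus (2) holds if $\delta$ was chosen small enough.

The system \eqref{f:coupled} is unchanged by an affine orthonormal change of coordinates in the target. So Proposition \ref{p:large} gives a steady soliton on $N\times G_D$ which has $[H]\neq0$ and satisfies (1). As $D\to\infty$, the functions $\theta_i$ tend to zero uniformly and $\lambda_1(G_D,B_D)\to\infty$. By Lemma \ref{l:spectrum}, (3) holds for large $D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
The first claim is Theorem \ref{t:main} with $f_0=0$. Fano manifolds have metrics of positive Ricci curvature by Yau's theorem \cite{Yau}, and so do the manifolds $\#^k\mathbb{CP}^2\#^l\overline{\mathbb{CP}}{}^2$ by Sha and Yang \cite{SY}. Reiser and Tripaldi \cite{RT} showed that every closed simply connected spin $5$-manifold has a weighted metric with $\Rc+\N^2f>0$, so Theorem \ref{t:main} applies to these as well.
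\end{proof}

\end{document}
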